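\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[Isotopy classes of Lagrangian tori]
{Isotopy classes of Lagrangian tori in link surgery $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An essential curve on the fiber of a fibered link determines a Lagrangian
torus in the Fintushel--Stern link surgery manifold. We compute the Floer
cohomology of every pair of these tori and classify them up to Hamiltonian
isotopy. Leaving aside curves parallel to two different link components, we
show that two tori are Lagrangian isotopic exactly when their curves lie in
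one orbit of the monodromy. We also find, in the K3 surface and in the knot
surgery manifolds $E(n)_K$ with $n\geq2$, infinitely many smoothly isotopic
Lagrangian tori no two of which are Lagrangian isotopic.
\end{abstract}

\maketitle

\section{Introduction}

Two Lagrangian tori in a symplectic $4$-manifold $X$ can be compared at three
levels:
\begin{itemize}
\item Smooth isotopy, through embedded tori.
\item Lagrangian isotopy, through embedded Lagrangian tori.
\item Hamiltonian isotopy, by the flow of a time dependent Hamiltonian on $X$.
If $X$ is simply connected this is the same as ambient symplectic isotopy.
\end{itemize}
Gauge theory gives obstructions at the first level and Floer cohomology at the
third. The second is harder to reach, since a Lagrangian isotopy of a torus
can sweep out area, and this changes Floer cohomology.

In \cite{Vid}, Vidussi found infinitely many homologous Lagrangian tori which
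are not smoothly isotopic, and in \cite{FS2} Fintushel and Stern separated such
tori by an integer invariant. These tori have the form
$L_\gamma=S^1\times\gamma$, with $\gamma$ a curve on the fiber $\Sigma$ of a
fibered link, and lie in the link surgery manifolds of \cite{FS1}. In
\cite{Kn}, Knapp computed the Floer cohomology of $L_{\gamma_0}$ and
$L_{\gamma_1}$ when the curves cross exactly once. He concluded that the tori
are not Hamiltonian isotopic, and gave finite families of them which are
nevertheless Lagrangian isotopic.

In \cite{Via}, Vianna constructed infinitely many Hamiltonian isotopy classes
of monotone tori in $\C P^2$. By a theorem of Dimitroglou Rizell, Goodman and
Ivrii \cite{DGI} these are all Lagrangian isotopic. Other smoothly isotopic
tori which are not Hamiltonian isotopic appear in \cite{Yau}. In
\cite{Se1,Se2}, Seidel produced smoothly isotopic \emph{spheres} which are not
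Lagrangian isotopic; for spheres the second and third levels coincide. See
\cite{PS} for a survey.

We prove the following.
\begin{itemize}
\item For arbitrary essential curves, the Floer cohomology of $L_{\gamma_0}$
and $L_{\gamma_1}$ is determined for all rank one local systems
(Theorem~\ref{thm:HF}). Knapp's groups, in characteristic two, arise for equal
curves and for intersection number one. The Hamiltonian classification follows
(Corollary~\ref{cor:ham}).
\item $L_{\gamma_0}$ and $L_{\gamma_1}$ are Lagrangian isotopic if and only if
a power of the monodromy takes $\gamma_0$ to $\gamma_1$ up to isotopy
(Theorem~\ref{thm:lag}). One case is left undecided, that of curves parallel to
two different components of $\partial\Sigma$. For knots the classification is
complete.
\item For every nontrivial fibered knot $K$ and $n\geq2$, the manifold $E(n)_K$
has a symplectic form with infinitely many smoothly isotopic Lagrangian tori
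which are pairwise not Lagrangian isotopic, and so does the K3 surface
(Theorem~\ref{thm:smooth}). We know of no earlier tori with this property in a
closed simply connected $4$-manifold.
\end{itemize}

Several of the tools are borrowed. Degenerating the fiber sum as in \cite{IP}
is Knapp's approach. That a change of almost complex structure acts on a torus
like a change of local system is the wall-crossing of \cite{FOOO,Au,Se4}; we
give a proof without virtual techniques. Moving a Lagrangian by analytic
continuation is due to Fukaya \cite{Fu}, underlies family Floer theory
\cite{Ab}, and was used by Yuan \cite{Yu} to propagate unobstructedness along
Lagrangian isotopies. The use of squared Dehn twists and gradings in
Section~\ref{sec:ex} comes from \cite{Se2}. The main new ingredient is a count
of the hypersurfaces along which Floer cohomology jumps, which is invariant
under Lagrangian isotopy by a concavity argument (Lemma~\ref{lem:inv}).

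\section{Construction}\label{sec:con}

Let $\Sigma$ be a compact connected surface of genus $g\geq1$ with $m\geq1$
boundary circles and an area form $\sigma$. Let $\phi$ be an area preserving
diffeomorphism which is the identity near $\partial\Sigma$. With $S^1=\R/\Z$,
put
\[
 Z=S^1\times\bigl(\R\times\Sigma\bigr)\big/\bigl((t+1,p)\sim(t,\phi(p))\bigr),
 \qquad \omega=d\theta\wedge dt+\sigma .
\]
This is a $\Sigma$-bundle over the torus $T^2$ with coordinates $(\theta,t)$.
Collapsing the boundary circles of the fibers gives a closed aspherical
symplectic manifold $\widehat Z$ with $m$ symplectic sections of square zero.

For $i=1,\dots,m$ let $X_i$ be a closed symplectic $4$-manifold containing a
symplectic torus $F_i$ of square zero and area one. We assume throughout that
\begin{equation}\label{eq:hyp}
 b_1(X_i)=0\quad\text{or}\quad b^+(X_i)>1 .
\end{equation}
Let $X$ be the symplectic sum of $\widehat Z$ and the $X_i$, formed so as to
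invert symplectic cutting. Thus $Z\subset X$, the components of $X\setminus Z$
are the manifolds $X_i\setminus F_i$, and each component of $\partial Z$ has a
neighborhood, its \emph{neck}, of the form $T^2\times(-\eta,\eta)\times\R/2\pi\Z$
with symplectic form $d\theta\wedge dt+d\varrho\wedge d\vartheta$. This
identifies $F_i$ with $T^2$.

When $\phi$ is the monodromy of a fibered link and the $X_i\setminus F_i$ are
simply connected, these are the manifolds of \cite{Kn}. There the form is
written $d\theta\wedge dt+\beta$, with $\beta$ closed and positive on the
fibers of a closed $3$-manifold. A map $(\theta,q)\mapsto(\theta+H(q),q)$ adds
$dH\wedge dt$ to $\beta$ and preserves every torus $S^1\times(\text{loop})$,
and a suitable $H$ puts $\beta$ in the above form near the meridians.

A \emph{curve} will mean a noncontractible embedded circle in the interior of
$\Sigma$, and $i(\cdot,\cdot)$ is the geometric intersection number in
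$\Sigma$. Isotopic curves are Hamiltonian isotopic in the interior of $\Sigma$
exactly when the isotopy sweeps out signed area zero. Each curve gives
Lagrangian tori
\[
 L_{\gamma,t}=S^1\times\{t\}\times\gamma\subset X,\qquad
 L_{\gamma,t+1}=L_{\phi(\gamma),t},\qquad L_\gamma=L_{\gamma,0}.
\]
Varying $t$ or isotoping $\gamma$ is a Lagrangian isotopy. A Hamiltonian
isotopy of $\gamma$, cut off in $t$, gives a Hamiltonian isotopy of
$L_{\gamma,t}$.

\section{Floer Cohomology with Local Coefficients}\label{sec:floer}

In this section $X$ is any closed symplectic $4$-manifold, and Lagrangians are
tori or spheres. Their Maslov indices are even, by orientability.

Let $\Lambda$ be the completed algebraic closure of the Novikov field over
$\Z/2$, with variable $T$, valuation $\val$, valuation ring $\Lambda_0$ and
$U=\{\val=0\}$. For a pair $L_0,L_1$ put $\Gamma=H_1(L_0)\oplus H_1(L_1)$. If
$Q\subset\Hom(\Gamma,\R)$ is a box, that is, a product of compact intervals
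with respect to a basis of $\Gamma$, put
\[
 \cO(Q)=\Bigl\{\sum_{\nu\in\Gamma}c_\nu z^\nu :
 \val(c_\nu)+\langle a,\nu\rangle\to\infty\text{ for all }a\in Q\Bigr\}.
\]
Then $R=\cO(\{0\})$ is the ring of analytic functions on the space
$\Hom(\Gamma,U)$ of pairs $\rho=(\rho_0,\rho_1)$ of rank one local systems. Let
$R_0\subset R$ consist of the series with coefficients in $\Lambda_0$. We say
\emph{congruent} for ``equal modulo $T^\epsilon$ for some $\epsilon>0$''.

Call a tame almost complex structure $J$ \emph{regular} for $L$ if all simple
$J$-spheres and all simple $J$-discs with boundary on $L$ are cut out
transversely, and the spheres with $c_1=1$ are transverse to $L$. This is a
generic condition. Simple spheres and discs then move in dimensions $2c_1-2$ and
$\mu-1$. The class of a nonconstant disc is a positive sum of classes of simple
discs \cite{La}. Hence nonconstant spheres have $c_1\geq1$, and nonconstant
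discs have $\mu\geq2$. The \emph{potential} of $(L,J)$ is
$W=\sum_uT^{\omega(u)}z^{\partial u}$, summed over the discs of index two
through a generic point of $L$.

\emph{Floer data} for a transverse pair $L_0,L_1$ consist of a generic path
$J_\tau$, $0\leq\tau\leq1$, with $J_j$ regular for $L_j$. Let $CF(L_0,L_1)$ be
the free $R_0$-module on $L_0\cap L_1$. The operator $d$ counts strips $u$ of
index one with weight $T^{\omega(u)}z^{\partial u}$, where the sides of $u$ are
closed up by fixed paths to base points. As in \cite{Oh},
\[
 d^2=(W_0+W_1)\cdot\mathrm{id}.
\]
The classical constructions of continuation maps, homotopies and triangle
products also apply, provided that every almost complex structure used on the
boundary of the domain is regular for the Lagrangian there. Indeed, a disc
bubble or a sphere with $c_1>0$ lowers the index by at least two. In generic
families with at most three parameters the only other spheres have $c_1=0$, and
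moduli spaces of dimension at most one avoid them \cite{MS}. In particular, when
the potentials vanish, a Hamiltonian isotopy which carries $J_j$ along with
$L_j$ induces a homotopy equivalence over $R$.

A generic \emph{path} between regular structures may contain structures with
discs of index zero. The next lemma avoids such paths on the boundary.

\begin{lemma}\label{lem:wall}
Let $C,C'$ be the complexes of a transverse pair for two choices of Floer data.
There is an analytic automorphism $\Psi=\Psi_0\times\Psi_1$ of
$\Hom(\Gamma,U)$, congruent to the identity, such that $W_j=W'_j\circ\Psi_j$
and $C\cong\Psi^*C'$ over $R_0$.
\end{lemma}

\begin{proof}
If the two paths have the same ends, the continuation map is congruent to the
identity, because only constant strips have small area. It is therefore an
isomorphism. So it suffices to change one end, say $J_1$ to $J_1'$. Write
$L=L_1$.

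Choose a Weinstein neighborhood $V$ of $L$ which meets $L_0$ in cotangent
fibers. Choose a perfect Morse function $f$ on $L$, with critical points in
general position, such that $L_0\cap L$ lies in the regular level $f=0$. If $L$
is a torus, we also ask that the saddles $s_1,s_2$ have the same value. Let
$\chi_s$ be the Hamiltonian flow of $\epsilon f$, pulled back to $V$ and cut
off. It preserves $L_0$, and $L'=\chi_1(L)$ meets $L$ at the critical points of
$f$. Equip $L$ with $J_1$ and holonomies $u$, and $L'$ with $\chi_{1*}J_1'$ and
holonomies $u'$.

All almost complex structures below can be kept near a compact family
independent of $\epsilon$. By the mean value inequality there is $\hbar>0$ such
that, for all small $\epsilon$, the strips for $(L,L')$ and the triangles for
$(L_0,L,L')$ of area less than $\hbar$ lie in $V$. Call these \emph{small}.
Since everything in $V$ is exact, their areas are determined by their corners
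and are $O(\epsilon)$.

Let $e\in CF(L,L')$ be the generator of Morse degree zero. If $L$ is a sphere,
$de=0$ by parity. Suppose $L$ is a torus. For Floer's choice of almost complex
structures the small strips are gradient lines \cite{Fl}. Any other choice
gives the same count: a nonconstant small continuation strip of index zero would
join critical points of equal degree and different value, and there are none.
Hence, up to a monomial and a power of $T$, the coefficient of $s_i$ in $de$ is
\[
 u_i'-u_i+T^{\hbar/2}g_i(u,u'),\qquad i=1,2,
\]
where $g_i$ is analytic with coefficients in $\Lambda_0$. By the contraction
principle, $de=0$ defines an analytic automorphism $u'=\Psi_1(u)$ congruent to
the identity. Make this substitution. Then $d^2e=0$ gives
$W_1=W_1'\circ\Psi_1$.

Now count triangles with a corner at $e$. Along $L_0$ use the path
$\chi_{s*}J_0$, every member of which is regular for $L_0$. Since $de=0$, we get
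a chain map from $C$ to $CF(L_0,L')$, and $\chi_1$ identifies the target with
$\Psi_1^*C'$. A small triangle has one side in a cotangent fiber, so it joins a
generator $p$ to $\chi_1(p)$, and its area is $\epsilon|f(e)|$. For $u'=u$ the
count of these triangles with holonomy weights is $1$, because $e$ represents
the unit in $T^*L$. After division by $T^{\epsilon|f(e)|}$ the chain map is thus
congruent to the identity.
\end{proof}

Call $L$ \emph{unobstructed} if its potential is zero. By the proof above this
does not depend on $J$. For unobstructed $L_0,L_1$, made transverse by a
Hamiltonian isotopy, let $HF_\rho(L_0,L_1)$ be the cohomology over $\Lambda$ of
the complex evaluated at $\rho$, and put
\[
 h(\rho)=\dim HF_\rho(L_0,L_1).
\]
Up to automorphisms $\Psi$ as in Lemma~\ref{lem:wall}, the function $h$ is
independent of choices and invariant under Hamiltonian isotopy, with first
homology groups identified along the isotopy. If the Lagrangians are
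$\Z/2N$-graded \cite{Se2}, the same holds in each degree.

For small $a\in H^1(L;\R)$, let $L^a$ be the graph in a Weinstein neighborhood
of a small closed $1$-form in the class $a$. It is well defined up to
Hamiltonian isotopy, and every Lagrangian $C^1$-close to $L$ is of this form.
The following is Fukaya's trick \cite{Fu}.

\begin{lemma}\label{lem:trick}
Fix Floer data for a transverse pair $L_0,L_1$. There is a box $Q$ with $0$ in
its interior such that the potentials and the entries of $d$ lie in $\cO(Q)$.
For $a=(a_0,a_1)\in Q$, the substitution
$z^\nu\mapsto T^{\langle a,\nu\rangle}z^\nu$ gives potentials and, after
rescaling the generators, a Floer complex for $L_0^{a_0},L_1^{a_1}$.
\end{lemma}

\begin{proof}
Represent $a_j$ by a form vanishing near $L_0\cap L_1$. There is a
diffeomorphism $\psi_a$, $C^1$-close to the identity, taking each $L_j$ to
$L_j^{a_j}$. For small $a$ the structures $\psi_{a*}J_\tau$ are tame, and they
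have the same moduli spaces as before. By Stokes' theorem, with the appropriate
sign convention for graphs, the area of a disc or strip $u$ changes by
$\langle a,\partial u\rangle$ and by terms depending only on its corners.
Gromov compactness for $\psi_{a*}J_\tau$ gives convergence at each such $a$.
\end{proof}

\section{Calculation of Floer Cohomology}\label{sec:calc}

We return to the manifolds of Section~\ref{sec:con}. Let $A\subset T^2$ be the
annulus $|t|\leq1/4$. Once the curves are arbitrary, $\widehat Z$ can contain
strips which pass through the tori $F_i$. The first lemma prevents them from
being completed by spheres in $X_i$.

\begin{lemma}\label{lem:spheres}
For every $E>0$ there are a complex structure $j$ on $T^2$ and compatible almost
complex structures $J_{X_i}$, each equal to the product of $j$ and the standard
structure on a neighborhood $T^2\times D^2$ of $F_i$, with the following
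property. If $v$ is a nonconstant $J_{X_i}$-sphere of area at most $E$ and
$v^{-1}(F_i)$ is a single point, then the image of that point is not in $A$.
\end{lemma}

\begin{proof}
Begin with any $j$, and take $J=J_{X_i}$ generic outside a product neighborhood
of $F=F_i$. Every nonconstant sphere leaves that neighborhood.

Let $K_{X_i}$ be the canonical class. We claim that $K_{X_i}+F$ is a nonnegative
combination of classes of $J$-curves. By Taubes \cite{Ta}, this holds for any
class whose Seiberg--Witten invariant (in the symplectic chamber, if $b^+=1$) is
nonzero. If $b^+>1$, then $K_{X_i}$ is such a class, and $F$ is a $J$-curve. If
$b^+=1$, then $b_1=0$ by \eqref{eq:hyp}. The moduli space for $K_{X_i}+F$ has
dimension $(K_{X_i}+F)\cdot F=0$. The conjugate class $-F$ has negative area,
hence zero invariant. The wall crossing formula \cite{LL} then gives the
invariant $\pm1$ for $K_{X_i}+F$. This proves the claim.

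Consider a simple sphere of class $\alpha$ which meets $F$ at a single point of
its domain, necessarily with order $k=\alpha\cdot F\geq1$. If $c_1(\alpha)>k$,
the adjunction inequality gives $\alpha^2\geq c_1(\alpha)-2\geq0$. Then $\alpha$
pairs nonnegatively with every $J$-curve, so
$k-c_1(\alpha)=(K_{X_i}+F)\cdot\alpha\geq0$, a contradiction. Such spheres form
a manifold of dimension $2(c_1(\alpha)-k)$ \cite[\S6]{CM}, which is therefore at
most zero. Passing to underlying simple curves, we see that the set
$B_i\subset T^2$ of contact points of the spheres $v$ in the statement is
countable.

It is also closed. In a Gromov limit of such spheres no nonconstant component
lies in the torus $F$. By positivity of intersections, each connected component
of the preimage of $F$ is a limit of intersection points, so this preimage is
connected. A nonconstant component touching it then meets $F$ at just one point.

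A compact countable subset of $T^2$ lies in an embedded disc of arbitrarily
small area. So some Hamiltonian diffeomorphism $\chi$ of $T^2$ moves
$\bigcup B_i$ off $A$. Extend $\chi$ to a Hamiltonian diffeomorphism of each
$X_i$ which is $\chi\times\mathrm{id}$ near $F_i$, and push forward $j$ and the
$J_{X_i}$.
\end{proof}

Let $\gamma_0,\gamma_1$ be transverse curves. Let $\ell_0,\ell_1\subset A$ be
the circles $t=0$ and $t=\frac18\sin2\pi\theta$. The tori
$L_j=\ell_j\times\gamma_j\subset A\times\Sigma$ are transverse, and $L_j$ is
Hamiltonian isotopic to $L_{\gamma_j}$. Write $x_j,y_j$ for the holonomies of
$\rho_j$ around $\ell_j,\gamma_j$. Let $C_A$ and $C_\Sigma$ be the complexes
which count immersed bigons, weighted by area and holonomy, for
$(\ell_0,\ell_1)$ in $A$ and for $(\gamma_0,\gamma_1)$ in $\Sigma$.

\begin{lemma}\label{lem:model}
For every $E>0$ there are Floer data for $L_0,L_1\subset X$ for which, modulo
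$T^E$, both potentials vanish and $CF(L_0,L_1)=C_A\otimes C_\Sigma$.
\end{lemma}

\begin{proof}
Take $j$ and $J_{X_i}$ from Lemma~\ref{lem:spheres}. On $\widehat Z$ take the
sum of the horizontal lift of $j$ and a fiberwise complex structure which is
standard near the $F_i$ and constant over $A$. The projection to $T^2$ is
holomorphic. Lift it to the universal cover of $T^2$ and apply the open mapping
theorem: every disc or strip in $\widehat Z$ with boundary on $L_0\cup L_1$ lies
over $A$.

Shrink the necks so that they miss $L_0\cup L_1$ and the chosen structures are
products on them. Identify the annulus $|\varrho|\leq\eta/2$ with part of the
conic $\{w_1w_2=\lambda\}\subset\C^2$, for $\lambda>0$, by
$\varrho=\frac12(|w_1|^2-|w_2|^2)$ and $\vartheta=\arg w_1$. This preserves
area. We obtain compatible structures $J^\lambda$ on $X$ which are products on
the necks, agree there with the conic for $|\varrho|\leq\eta/2$, and converge
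away from $\partial Z$ to the chosen structures as $\lambda\to0$. Near
$\partial Z$, a $J^\lambda$-curve is a holomorphic curve in $T^2\times\C^2$. So,
as in \cite{IP,Kn}, a sequence of discs, strips or spheres of area at most $E$,
with $\lambda\to0$, has a subsequence converging to a genus zero stable map into
$\widehat Z\cup\bigcup X_i$.

Suppose the members of such a sequence are discs or strips which meet
$\partial Z$. Then the limit meets $\bigcup F_i$. Each connected component $G$
of the preimage of $\bigcup F_i$ is an interior point or a tree of constant
spheres. Draw a small loop around $G$ on each adjacent nonconstant branch. In
the approximating curves these loops bound a region on which $w_1$ has no zero,
so the winding numbers of $w_1$ sum to zero. They are positive for branches in
$\{w_2=0\}$ and, since $w_1=\lambda/w_2$, negative for branches in $\{w_1=0\}$.
Hence $G$ is adjacent both to a nonconstant sphere $v$ in some $X_i$ and to a
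nonconstant component in $\widehat Z$. The latter has boundary, because
$\widehat Z$ is aspherical, so $G$ maps into $A$.

The components with boundary form a connected subtree of the domain, and we have
shown that every $G$ touches it. A second point of $v^{-1}(F_i)$ would give a
second path from $v$ to this subtree, which is impossible in genus zero. Thus
$v$ contradicts Lemma~\ref{lem:spheres}.

For small $\lambda$, therefore, all discs and strips of area at most $E$ lie in
$Z$. By the open mapping theorem they lie in $A\times\Sigma'$, where $\Sigma'$
is $\Sigma$ with the collars of the necks removed. For small $\lambda$ no
nonconstant sphere of area at most $E$ meets $A\times\Sigma'$ either, since a
limit of such spheres would have a nonconstant component in $\widehat Z$.

On $A\times\Sigma$ the structure is a product. There are no nonconstant discs,
as $\ell_j$ and $\gamma_j$ are noncontractible. Holomorphic strips in a surface
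are regular, the nonconstant ones have positive index, and those of index one
are the immersed bigons \cite{dSRS}. So the strips of area at most $E$ are
regular, and those of index one are products of a bigon and a constant. By
Gromov compactness and the implicit function theorem, these counts persist for
Floer data sufficiently close to $J^\lambda$.
\end{proof}

Tori at different levels $t\in\R/\Z$ are disjoint, and the origin of $t$ is
arbitrary. So the next theorem covers all pairs.

\begin{theorem}\label{thm:HF}
The tori $L_{\gamma,t}$ are unobstructed. For any curves $\gamma_0,\gamma_1$ and
any Floer data, $HF_\rho=HF_\rho(L_{\gamma_0},L_{\gamma_1})$ is as follows.
\begin{enumerate}
\item[(a)] Suppose the curves are not isotopic, and let
$r=i(\gamma_0,\gamma_1)$. There is an analytic function $\xi(x_0,y_0,y_1)$,
congruent to $x_0$, such that
\[
 HF_\rho\cong H^*(S^1)\otimes\Lambda^{r}\ \text{ if }x_1=\xi(x_0,y_0,y_1),
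 \qquad HF_\rho=0\ \text{ otherwise}.
\]
\item[(b)] If the curves are isotopic but not Hamiltonian isotopic, then
$HF_\rho=0$ for all $\rho$.
\item[(c)] If the curves are Hamiltonian isotopic, there is an analytic map
$\xi$, congruent to the identity, such that
\[
 HF_\rho\cong H^*(T^2)\otimes\Lambda\ \text{ if }\rho_1=\xi(\rho_0),
 \qquad HF_\rho=0\ \text{ otherwise}.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ham}
Let $t_0,t_1\in[0,1)$. The tori $L_{\gamma_0,t_0}$ and $L_{\gamma_1,t_1}$ are
Hamiltonian isotopic in $X$ if and only if $t_0=t_1$ and the curves are
Hamiltonian isotopic in $\Sigma$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:HF}]
By Lemmas~\ref{lem:wall} and~\ref{lem:model}, the potentials vanish modulo every
power of $T$, so they vanish.

The assertions are unaffected by Hamiltonian isotopy and by the automorphisms
$\Psi$, so we work with $L_j=\ell_j\times\gamma_j$ and fix Floer data. The
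complex has $2M$ generators, where $M=\#(\gamma_0\cap\gamma_1)$. Let
$e_1(\rho)\leq\dots\leq e_M(\rho)$ be the $M$ smallest valuations of diagonal
entries in the Smith normal form of $d(\rho)$ over $\Lambda_0$. The other
entries vanish because $d^2=0$, and $h(\rho)$ is twice the number of infinite
$e_i(\rho)$.

We first show that for the model $C_A\otimes C_\Sigma$ there is a constant $c$
with
\begin{equation}\label{eq:model}
 e_i\leq c\quad(i\leq M-k),\qquad v-c\leq e_i\leq v+c\quad(i>M-k).
\end{equation}
Here $k=r$ and $v=\val(x_1-x_0)$ in case (a), $k=0$ in case (b), and $k=2$ and
$v=\min\{\val(x_1-x_0),\val(y_1-y_0)\}$ in case (c).

The complex $C_A$ has two generators and two bigons of equal area. Its
differential is $x_1-x_0$, up to a monomial and a fixed power of $T$. In case
(c) we may take $\gamma_1$ to be a small pushoff of $\gamma_0$, so that
$C_\Sigma$ has the same form with $y_1-y_0$, and \eqref{eq:model} follows.

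In general $C_\Sigma$ is a direct sum indexed by pairs of lifts of the two
curves to the universal cover, modulo deck transformations. Suppose no
nontrivial deck transformation preserves both lifts. Then rescaling the
generators by monomials removes the holonomies from that summand, and rescaling
by powers of $T$ removes the areas. In case (a) all summands are of this kind.
So $C_\Sigma$ is independent of $y_0,y_1$, and over $\Lambda$ it is the
combinatorial Floer complex, whose homology has dimension $i(\gamma_0,\gamma_1)$
\cite{dSRS}. Over $\Lambda_0$ it splits into $r$ summands of rank one and some
two-term complexes with nonzero differential. Tensoring with $C_A$ gives
\eqref{eq:model}.

In case (b), one summand is the complex of two core circles in the annular
cover. Each other summand is the complex of two lines in a plane, with unlinked
ends and finitely many crossings. We may enlarge the area of the cover outside a
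compact set containing the bigons. The lines can then be separated by a
compactly supported Hamiltonian isotopy. So can the circles, since the signed
area between them is nonzero. Thus $C_\Sigma$ is contractible over $R$. The
entries of a contracting homotopy have valuation bounded below, which gives
\eqref{eq:model}.

Now let $e_i$ refer to the actual complex. For an integer $n>c$, apply
Lemma~\ref{lem:model} with $E=n$. Let $\Psi^{(n)}$ be the automorphism of
Lemma~\ref{lem:wall} comparing the fixed data with the resulting data, and put
$v_n=v\circ\Psi^{(n)}$. The numbers $\min(e_i,n)$ depend only on the matrix
modulo $T^n$. Hence
\begin{equation}\label{eq:actual}
 e_i\leq c\quad(i\leq M-k),\qquad
 |\min(e_i,n)-\min(v_n,n)|\leq c\quad(i>M-k).
\end{equation}
This finishes the proof when $k=0$.

Consider (a) with $r>0$. Since $\Psi^{(n)}$ is congruent to the identity, the
contraction principle gives an analytic function $\xi_n(x_0,y_0,y_1)$, congruent
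to $x_0$, with $v_n=\val(x_1-\xi_n)$. At a point with $x_1=\xi_n$,
\eqref{eq:actual} gives $e_M\geq n-c$, and then $v_{n'}\geq n-2c$ for all
$n'\geq n$. Thus $\val(\xi_{n'}-\xi_n)\geq n-2c$ everywhere, and the $\xi_n$
converge uniformly to an analytic function $\xi$ congruent to $x_0$. On the
graph of $\xi$ we have $v_n\to\infty$, so exactly $k$ of the $e_i$ are infinite.
Off the graph $v_n$ is eventually constant, so all $e_i$ are finite. Case (c) is
the same, with $\rho_1=\xi_n(\rho_0)$ in place of $x_1=\xi_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ham}]
Sufficiency was noted in Section~\ref{sec:con}. Suppose the tori are Hamiltonian
isotopic. By (c), applied to one torus and itself, each $\rho_0$ has exactly one
partner $\rho_1$ with $HF_\rho\neq0$. If $t_0\neq t_1$, or in cases (a) and (b),
it has none or infinitely many.
\end{proof}

\section{Lagrangian Isotopy}\label{sec:lag}

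For generic $\rho$ all the groups in Theorem~\ref{thm:HF} vanish, so an
invariant of Lagrangian isotopy has to come from the locus where they do not. We
define one in any closed symplectic $4$-manifold.

Let $L,P$ be unobstructed, and let $h_{\min}(L,P)$ be the minimum of $h$. The
sets $\{h\geq r\}$ are cut out by minors of $d$. For $r>h_{\min}$, let $D_r$ be
the union of the finitely many irreducible hypersurfaces in $\Hom(\Gamma,U)$ on
which $h$ is generically equal to $r$. The ring $\cO(Q)$ is the affinoid algebra
of a product of annuli. It is regular and has trivial Picard group \cite{vdP},
so it has unique factorization. In particular $D_r$ has a reduced equation
$f_r=\sum c_\nu z^\nu\in R$, which is a unit if $D_r$ is empty. Put
\[
 \Delta_r(L,P)=\text{convex hull of }
 \{\nu\in\Gamma:\val(c_\nu)\text{ is minimal}\}.
\]
A unit of $R$ is the product of a scalar, a monomial and an element congruent to
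$1$, and the automorphisms $\Psi$ are congruent to the identity. So, up to
translation, the polytope $\Delta_r$ is independent of choices and invariant
under Hamiltonian isotopy.

A \emph{line of tori} is a Lagrangian isotopy $P_t$ of unobstructed tori,
defined for all $t\in\R$, whose flux per unit time is a constant class
$\kappa\in H^1(P_t;\R)$. We regard $\kappa$ as a linear function on
$\Gamma\otimes\R$ which vanishes on $H_1(L)$, and set
\[
 n_r(L)=\sum_{t\in\R}\operatorname{length}\kappa\bigl(\Delta_r(L,P_t)\bigr)
 \in[0,\infty].
\]

\begin{lemma}\label{lem:inv}
\begin{enumerate}
\item Unobstructedness is preserved by Lagrangian isotopy. The number
$h_{\min}(L,P)$ is invariant under Lagrangian isotopy of $L$ and of $P$. In the
graded case so is $\min_\rho\dim HF^k_\rho(L,P)$, for each $k$.
\item For a fixed line of tori and $r>h_{\min}$, the number $n_r(L)$ is
invariant under Lagrangian isotopy of $L$.
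\end{enumerate}
\end{lemma}

\begin{proof}
The substitution in Lemma~\ref{lem:trick} takes nonzero series to nonzero
series. Applied to the potentials and to the minors of $d$, this shows that
everything in (1) is locally constant along an isotopy.

For (2), let $B$ be a small open ball about $0\in H^1(L;\R)$. It suffices to
show that $n_r(L^a)$ is constant for $a\in B$. We do this by constructing a
concave function on $B\times\R$.

Fix $(a,t)\in B\times\R$. Make $L^a$ transverse to $P_t$ by a Hamiltonian
isotopy and apply Lemma~\ref{lem:trick}, obtaining a complex over some $\cO(Q)$.
For $(a',t')$ near $(a,t)$, the point $b=(a'-a,(t'-t)\kappa)\in Q$ corresponds
to the pair $L^{a'},P_{t'}$, up to Hamiltonian isotopy. Define the hypersurface
$D_r$ for the complex over $\cO(Q)$, and let $\sum c_\nu z^\nu$ be its reduced
equation. The locus where $\val(z^\nu)=\langle b,\nu\rangle$ for all $\nu$ is an
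affinoid subdomain. Restriction to an affinoid subdomain preserves reducedness
and codimension \cite[\S7.3]{BGR}. So the series restricts to a reduced equation
of $D_r$ for the pair $L^{a'},P_{t'}$. Put
\[
 G(a',t')=\min_\nu\bigl(\val(c_\nu)+\langle b,\nu\rangle\bigr).
\]
This function is concave and piecewise affine near $(a,t)$. The exponents which
attain the minimum have convex hull $\Delta_r(L^{a'},P_{t'})$. The derivative of
$G$ in a direction $(\dot a,\dot t)$ is the minimum of $(\dot a,\dot t\kappa)$
on that polytope.

The polytopes are independent of choices up to translation. So, where two such
local functions are both defined, their difference has directional derivatives
which are linear in the direction at every point. Being piecewise affine, the
difference is locally affine. Since $B\times\R$ is simply connected, we can add
affine functions to the local functions so that they patch. The result is a
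finite concave function $G$ on $B\times\R$.

The drop in $\partial_tG$ at $(a,t)$ is the length of
$\kappa(\Delta_r(L^a,P_t))$. Therefore
\[
 n_r(L^a)=-s_+(a)-s_-(a),\qquad
 s_\pm(a)=\lim_{t\to+\infty}\frac{G(a,\pm t)}{t}\in[-\infty,\infty).
\]
Given $a,a'\in B$, write $a=\lambda a'+(1-\lambda)a''$ with $a''\in B$ and
$0<\lambda<1$. By concavity,
\[
 G(a,\pm\lambda t)\geq\lambda\,G(a',\pm t)+(1-\lambda)\,G(a'',0).
\]
Dividing by $\lambda t$ gives $s_\pm(a)\geq s_\pm(a')$. By symmetry $s_\pm$ is
constant.
\end{proof}

We also need to separate orbits of curves by intersection numbers. We use the
standard theory of measured laminations and the Nielsen--Thurston classification
\cite{FLP}. In the next lemma curves are taken up to isotopy, and
\emph{periodic} means fixed by a positive power of $\phi$.

\begin{lemma}\label{lem:curves}
Let $\gamma,\gamma'$ be curves in different $\phi$-orbits, neither of them
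parallel to the boundary. After possibly exchanging them, there is a curve
$\delta$ with
\[
 0<i(\gamma,\delta)<i(\phi^k\gamma',\delta)\quad\text{for all }k\in\Z .
\]
\end{lemma}

\begin{proof}
If exactly one of the curves is periodic, let it be $\gamma'$. Give the interior
of $\Sigma$ a complete hyperbolic metric of finite area. Let $l$ be the length
function on compactly supported measured laminations. Let $\mathcal C$ be the
closure of the set of laminations $\phi^k\gamma'/l(\phi^k\gamma')$. It is
compact.

A point of $\mathcal C$ outside that set has the form
$\lambda=\lim\phi^{k_j}\gamma'/l_j$ with $l_j\to\infty$. If there is such a
point, neither $\gamma'$ nor $\gamma$ is periodic. For every $n$,
\[
 i(\lambda,\phi^n\lambda)=\lim i(\gamma',\phi^n\gamma')/l_j^2=0 .
\]
A family of disjoint minimal laminations is finite, so each minimal component of
$\lambda$ is periodic. Also $i(\lambda,c)=0$ for every periodic curve $c$, since
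$i(\phi^{k_j}\gamma',c)$ is bounded.

In each component $V$ of $\Sigma\setminus\gamma$ other than a pair of pants,
choose a minimal measured lamination $\nu_V$ which fills $V$ and whose support
is preserved by no pseudo-Anosov map of $V$. The last condition excludes only
countably many supports. Put $\nu=\gamma+\sum\nu_V$.

Suppose $\lambda\in\mathcal C$ has $i(\lambda,\nu)=0$. Then each minimal
component of $\lambda$ is $\gamma$ or the support of some $\nu_V$. As $\gamma$
is not in the orbit of $\gamma'$, the lamination $\lambda$ is a limit as above.
So $\gamma$ is not periodic and is not a component of $\lambda$. Hence some
$\nu_V$ has the support of a component. A power of $\phi$ preserves this
support, hence $V$, and is not pseudo-Anosov on $V$. So $V$ contains a periodic
curve which is not parallel to $\partial V$. This curve crosses $\nu_V$, hence
$\lambda$, which is a contradiction.

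Thus $i(\cdot,\nu)>0$ on $\mathcal C$. By compactness, and because lengths of
closed geodesics are bounded below, there is $\epsilon>0$ with
$i(\phi^k\gamma',\nu')>\epsilon$ for all $k$ and all $\nu'$ near $\nu$. Since
$i(\gamma,\nu)=0$, we also have $i(\gamma,\nu')<\epsilon$ for $\nu'$ near $\nu$.
Weighted curves which cross $\gamma$ are dense among measured laminations, so we
may take $\nu'$ to be a positive multiple of such a curve $\delta$.
\end{proof}

\begin{theorem}\label{thm:lag}
Let $X$ be as in Section~\ref{sec:con}, and let $\gamma,\gamma'$ be curves which
are not parallel to two different components of $\partial\Sigma$. Then
$L_{\gamma,t}$ and $L_{\gamma',t'}$ are Lagrangian isotopic in $X$ if and only
if $\gamma'$ is isotopic in $\Sigma$ to $\phi^k(\gamma)$ for some $k\in\Z$.
\end{theorem}

\begin{proof}
Sufficiency was noted in Section~\ref{sec:con}, and we may take $t=t'=0$.

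For any curve $\delta$, the family $P_t=L_{\delta,t}$ is a line of tori with
$\kappa=\pm[d\theta]$. It is disjoint from $L_\gamma$ unless $t\in\Z$, and
$P_k=L_{\phi^k\delta}$. We have $h_{\min}=0$. Let $r\geq1$. By
Theorem~\ref{thm:HF}, the hypersurface $D_{2r}$ for the pair $L_\gamma,P_k$ is
empty unless $i(\gamma,\phi^k\delta)=r$; note that the locus in case (c) has
codimension two. If $i(\gamma,\phi^k\delta)=r$, its equation $x_1-\xi$ is
congruent to $x_1-x_0$, so $\kappa(\Delta_{2r})$ has length one. Hence
\begin{equation}\label{eq:count}
 n_{2r}(L_\gamma)=\#\{k\in\Z:\ i(\phi^k\gamma,\delta)=r\}.
\end{equation}

Suppose the curves lie in different orbits. Then at most one of them is parallel
to the boundary. If one is, call it $\gamma'$ and choose $\delta$ with
$i(\gamma,\delta)>0$. Otherwise take $\delta$ from Lemma~\ref{lem:curves}. In
both cases put $r=i(\gamma,\delta)$. By \eqref{eq:count}, $n_{2r}(L_\gamma)>0$
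and $n_{2r}(L_{\gamma'})=0$. By Lemma~\ref{lem:inv} the tori are not Lagrangian
isotopic.
\end{proof}

The numbers \eqref{eq:count} all vanish for curves parallel to the boundary,
which is why the proof does not decide the excluded case.

\section{Examples}\label{sec:ex}

For the trefoil and the figure eight knot, $\Sigma$ is a torus with one hole,
and the monodromy acts on $H_1(\Sigma)$ by a matrix conjugate in $GL_2(\Z)$ to
\[
 \begin{bmatrix}1&1\\-1&0\end{bmatrix}\qquad\text{or}\qquad
 \begin{bmatrix}2&1\\1&1\end{bmatrix}
\]
respectively. By Theorem~\ref{thm:lag}, the Lagrangian isotopy classes of the
nullhomologous tori $L_\gamma$ correspond to the orbits of this matrix on
primitive vectors up to sign, with one more class for the boundary.

The map $\phi$, applied in every fiber of $Z$, extends by the identity to a
symplectomorphism of $X$. For the figure eight knot every orbit of primitive
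vectors is infinite. So for nonseparating $\gamma$ the tori $L_{\phi^k\gamma}$,
$k\in\Z$, are related both by Lagrangian isotopies and by symplectomorphisms,
but by Corollary~\ref{cor:ham} no two are Hamiltonian isotopic.

We do not know whether two tori of the form $L_\gamma$ can be smoothly isotopic
without being Lagrangian isotopic. Other tori in knot surgery manifolds can. The
next theorem includes the K3 surface ($n=2$, $g=0$) and the smooth manifold
$E(2)_{\text{Trefoil}}$ of Knapp's example.

\begin{theorem}\label{thm:smooth}
Let $K$ be a fibered knot of genus $g\geq0$, and let $n\geq2$ with $n+2g\neq3$.
Then $E(n)_K$ has a symplectic form, obtained by symplectic sum, with Lagrangian
tori $L^{(j)}$, $j\in\Z$, any two of which are smoothly isotopic and related by
a symplectomorphism, and no two of which are Lagrangian isotopic.
\end{theorem}

\begin{proof}
Let $Y$ be the Kummer surface, the minimal resolution of $(\C/\Z[i])^2/\pm1$.
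The form $dz_1\wedge dz_2$ induces a nowhere zero holomorphic form $\Omega$ on
$Y$. Give $Y$ the symplectic form $\operatorname{Re}\Omega$, for which smooth
complex curves are Lagrangian. Fix an irrational number $\alpha$, and define
\begin{align*}
 F&=\text{the image of }
   \{\operatorname{Im}z_1=\tfrac14,\ \operatorname{Im}z_2=0\},\\
 L&=\text{the image of }\{z_2=i\alpha\},\\
 S_j&=\text{the proper transform of the image of }\{z_1=jz_2\},\quad j\in\Z.
\end{align*}
Then $F$ is a symplectic torus of square zero, $L$ is a Lagrangian torus, and
the $S_j$ are Lagrangian spheres. The torus $F$ misses $L$ and every $S_j$. Each
$S_j$ meets $L$ transversely in one point $p_j$, and these points are distinct.
Distinct spheres meet transversely: the corresponding graphs have different
slopes, so they are transverse, and they separate over the singular points.

Deforming the linear complex structure on $\R^4$ until $F$ is complex identifies
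$(Y,F)$ smoothly with $E(2)$ and an elliptic fiber. In particular $Y\setminus F$
is simply connected. Form the symplectic sum of $Y$ along $F$ with $E(n-2)_K$
or, if $n=2$, with the product of $S^1$ and zero surgery on $K$. The result is
$X=E(n)_K$. As in Section~\ref{sec:con}, it contains $Y\setminus F$ as an open
symplectic submanifold.

Let $\tau_j$ be the Dehn twist along $S_j$, and put $L^{(j)}=\tau_j^2(L)$. Since
$\tau_j^2$ is smoothly isotopic to the identity \cite{Se1}, these tori are
smoothly isotopic.

The class $c_1(X)$ is dual to $-(n-2+2g)[F]$, so it is divisible by some
$N\geq2$. Thus $X$ carries a Maslov cover for $\Z/2N$-gradings \cite{Se2}. On
the simply connected set $Y\setminus F$ this is the reduction of the cover for
$\Z$-gradings of $Y$. Complex curves in $Y$ are special Lagrangian of one common
phase after hyperk\"ahler rotation. With the resulting gradings, every
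transverse intersection point of two of them has degree $1$. All our Lagrangians
are graded in $X$, so their Maslov indices are divisible by $2N\geq4$, and they
are unobstructed.

We find the degrees of the generators of $CF(S_l,L^{(j)})$. The graded twist is
trivial away from $S_j$ and satisfies $\tau_j(S_j)=S_j[-1]$ \cite{Se2}. Hence
$S_j$ meets $\tau_j^k(L)$ in a single point, of degree $1+k$. In particular
\begin{equation}\label{eq:three}
 HF^3_\rho(S_j,L^{(j)})\neq0\quad\text{for all }\rho .
\end{equation}

Now let $l\neq j$. Up to Hamiltonian isotopy, we may define $\tau_j$ in a
neighborhood $T^*S^2$ of $S_j$ which $L$ meets in one cotangent fiber $P$, and
which $S_l$ meets in other cotangent fibers, none antipodal to $P$. For each
such fiber $P'$, the set $P'\cap\tau_j^2(P)$ consists of two transverse points,
corresponding to the two geodesics of length less than $2\pi$ between the base
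points. Their degrees are local quantities, so we may compute them in $T^*S^2$.
There we have Seidel's exact sequence \cite{Se3}
\[
 HF^*(P',S_j)\otimes HF^*(S_j,\tau_j^kP)\to HF^*(P',\tau_j^kP)
 \to HF^*(P',\tau_j^{k+1}P)\xrightarrow{\ +1\ }.
\]
The first term has rank one and degree $2+k$, and $HF^*(P',P)=0$. Taking $k=0$
and then $k=1$ shows that the two points have degrees $1$ and $2$. The only
other point of $S_l\cap L^{(j)}$ is $p_l$, of degree $1$. Hence in $X$, whatever
the differential is,
\begin{equation}\label{eq:one}
 HF^*_\rho(S_l,L^{(j)})\text{ lies in degrees $1$ and $2$, and }
 \dim HF^1_\rho=\dim HF^2_\rho+1 .
\end{equation}

Suppose $L^{(j)}$ and $L^{(k)}$ are Lagrangian isotopic, with $j\neq k$. The
isotopy carries the grading of the first to that of the second, shifted by some
$s\in\Z/2N$. By Lemma~\ref{lem:inv}(1), their minimal graded Floer dimensions
against each $S_l$ agree up to this shift. For $l\neq j,k$, \eqref{eq:one} shows
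that for both tori the largest dimension occurs in degree $1$ and nowhere else.
So $s=0$. For $l=j$, the group in degree $3$ is always nonzero for $L^{(j)}$ by
\eqref{eq:three}. It is zero for $L^{(k)}$ by \eqref{eq:one}, since
$3\not\equiv1,2\pmod{2N}$. This is a contradiction.
\end{proof}

\end{document}
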